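\documentclass[10pt,a4paper]{article}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{The external source model and the two-matrix model\\ in the multi-cut regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Hermitian random matrix model with external source when the eigenvalues fill several intervals. The potential is real analytic, and the limiting spectrum of the source is a finite union of points and intervals. No symmetry or smallness is required. In the regular case we expand the partition function to all orders in $1/N$, in terms of a theta function and its derivatives. The dimension of the theta function is the number of intervals minus the number of groups into which the source locks the eigenvalues. The numbers of eigenvalues in the intervals follow a discrete Gaussian law, and linear statistics are Gaussian once these numbers are fixed. The same results hold for the two-matrix model.

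The proof cuts an ensemble of non-intersecting paths into elementary pieces. Each piece is analysed by a maximum principle for exponential sums under the heat flow.
\end{abstract}

\section{Introduction}

Let $A$ be a fixed Hermitian matrix of size $N$, and give each Hermitian matrix $M$ the weight $\exp(-N\Tr(V(M)-AM))$. This is the model with external source of Br\'ezin and Hikami \cite{BH} and Zinn-Justin \cite{ZJ}. Its partition function, written in terms of the eigenvalues $\Lambda$ of $M$, is
\begin{equation}\label{eq:Z}
Z_N=\int_{\lambda_1<\dots<\lambda_N}\Delta(\Lambda)^2e^{-N\sum V(\lambda_i)}I_N(\Lambda,A)\,d\Lambda,
\qquad I_N(\Lambda,A)=\int_{U(N)}e^{N\Tr \Lambda UAU^*}dU .
\end{equation}
Here $\Delta$ is the Vandermonde determinant, and $I_N$ is the Harish-Chandra--Itzykson--Zuber (HCIZ) integral.

Precise asymptotics have mostly come from Riemann--Hilbert problems adapted to special sources. Bleher, Delvaux and Kuijlaars \cite{BDK} treated an even polynomial $V$ and a source with eigenvalues $\pm a$ of equal multiplicity. They found that $\ell$ intervals of eigenvalues lead to a Riemann surface of genus $\ell-1$ or $\ell-2$, according to whether a constraint in their equilibrium problem is active. Mart\'{\i}nez-Finkelshtein and Silva \cite{MFS} obtained the spectral curve for two source eigenvalues without symmetry. Claeys and Wang \cite{CW} treated an equispaced source with convex $V$. For the closely related two-matrix model, see \cite{DKM}.

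Much more is known when $A=0$. With several intervals, the numbers of eigenvalues in them fluctuate, and $Z_N$ contains an oscillating theta function. This was predicted by Bonnet, David and Eynard \cite{BDE}, and to all orders by Eynard \cite{Ey}. It was proved by Shcherbina \cite{Sh1} and by Borot and Guionnet \cite{BG2}, and extended to analytic many-body interactions \cite{BGK} and to discrete ensembles \cite{BGG}.

These theorems do not apply to \eqref{eq:Z}, because too little is known about the interaction $I_N$. Its leading order was found by Matytsin \cite{Mat} and proved by Guionnet and Zeitouni \cite{GZ,Gui}, with an error $o(N^2)$ in the exponent. The theta function only becomes visible at precision $o(1)$. The expansions in \cite{GN,Nov} reach that precision, but they require a weak source.

This paper proves the multi-cut expansion for regular models with a source of any strength, and for regular two-matrix models. It also gives the general form of the two genus formulas of \cite{BDK}.

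\section{Statement of results}

\subsection{Spectral curves}

We write $G_\mu(z)=\int (z-a)^{-1}d\mu(a)$, and $\mathbb H$ for the upper half-plane. A positive measure is \emph{thick} if its support is a finite union of points and compact intervals, and on each such interval $[c,d]$ it has a density bounded below by a positive multiple of $\sqrt{(x-c)(d-x)}$. It is \emph{regular} if there are only intervals, and the density is this square root times a positive real analytic function on $[c,d]$. The \emph{gap levels} of $\mu$ are the numbers $\mu((-\infty,u))$ with $u$ in a bounded gap of $\supp\mu$.

\begin{definition}\label{def:curve}
Let $\mu,\nu$ be compactly supported measures of equal mass. A \emph{spectral curve} for $(\mu,\nu)$ consists of compact sets $S,T$, lying on disjoint closed arcs of $\overline{\mathbb R}$, and holomorphic functions $x$ on $\overline{\mathbb C}\setminus T$ and $y$ on $\overline{\mathbb C}\setminus S$, such that
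\begin{itemize}
\item $x$ and $y$ are real on the real line, and $\Im x>0>\Im y$ in $\mathbb H$;
\item $x(S)=\supp\mu$, and $y-G_\mu(x)$ is holomorphic near the arc of $S$;
\item $y(T)=\supp\nu$, and $x-G_\nu(y)$ is holomorphic near the arc of $T$.
\end{itemize}
\end{definition}

\begin{proposition}\label{prop:exist}
Two thick probability measures with no common gap level have a spectral curve.
\end{proposition}

Put $\xi_t=(1-t)x+ty$. For $\zeta\in\mathbb H$ let $\tau(\zeta)\in(0,1)$ be the time $t$ at which $\xi_t(\zeta)$ is real. The \emph{liquid region} is the closure of the set of points $(\tau(\zeta),\xi_{\tau(\zeta)}(\zeta))$. It is the region filled by non-intersecting Brownian bridges from $\mu$ to $\nu$.

The function $\tau$ extends to the real line. For thick measures it has one maximum on each gap of $S$ and one minimum on each gap of $T$ (Lemma~\ref{lem:slices}). We call these values the \emph{merging times} and the \emph{splitting times}. At a merging time two groups of paths join, and at a splitting time a group divides.

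\subsection{The regular case}

Let $\nu_N$ be the empirical measure of $A$, and let $\nu$ be a thick probability measure. We assume that the eigenvalues of $A$ are at distance $o(1)$ from $\supp\nu$, and that
\[
\delta_N=N(G_{\nu_N}-G_\nu)
\]
is bounded on compact subsets of $\mathbb C\setminus\supp\nu$. For example, $A$ may consist of the quantiles of $\nu$. We allow $V$ to take the value $+\infty$.

The model is \emph{regular} if there is a probability measure $\mu$ with the following properties.
\begin{itemize}
\item[(R1)] The measure $\mu$ is regular, with $\ell$ intervals, and $V$ is real analytic near $\supp\mu$.
\item[(R2)] Cutting $\mu$ and $\nu$ at $r-1\ge0$ common gap levels gives $r$ pairs, the \emph{blocks}, which have spectral curves with disjoint liquid regions. Within a block, no merging time equals a splitting time.
\item[(R3)] For every $\delta>0$ the following holds with probability $1-O(N^{-\infty})$. The empirical measure of $M$ is within $\delta$ of $\mu$ in the bounded Lipschitz metric. Every eigenvalue is within $\delta$ of $\supp\mu$. Each block contains as many eigenvalues of $M$ as of $A$.
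\end{itemize}

If $\mu$ and $\nu$ have no common gap level, then $r=1$ and the curve in (R2) exists by Proposition~\ref{prop:exist}. The first statement in (R3) is the law of large numbers, which is the subject of \cite{GZ,Gui}. The other two say that there are no stray eigenvalues. They play the part of the strict variational inequalities in \cite{BDK}.

\subsection{Asymptotic expansion and fluctuations}

Put
\[
g=\ell-r .
\]
Let $\mathbf n\in\mathbb Z^g$ list the numbers of eigenvalues near the intervals of $\supp\mu$, omitting the last interval of each block. Let $\boldsymbol\epsilon\in\mathbb R^g$ list the corresponding masses of $\mu$. Below, a polynomial in $\delta_N$ means a continuous polynomial on the space of bounded holomorphic functions outside a small neighbourhood of $\supp\nu$.

\begin{theorem}\label{thm:main}
Suppose that the model is regular. There are a constant $\mathsf F_0$, a positive definite $g\times g$ matrix $\mathsf B$, affine maps $\mathsf F_1$ and $\mathbf e$, and polynomials $\mathsf F_2,P_1,P_2,\dots$, all independent of $N$, with the following properties. Write $\mathbf q=\mathbf n-N\boldsymbol\epsilon-\mathbf e(\delta_N)$.
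\begin{enumerate}
\item[\rm(a)] For every $K$,
\begin{multline}\label{eq:main}
Z_N=N^{-\frac{g+1}{12}}\,e^{N^2\mathsf F_0+N\mathsf F_1(\delta_N)+\mathsf F_2(\delta_N)}\\
\times\Bigg[\sum_{\mathbf n\in\mathbb Z^g}e^{-\frac12\langle\mathbf q,\mathsf B\mathbf q\rangle}\Big(1+\sum_{k=1}^{K-1}\frac{P_k(\mathbf q,\delta_N)}{N^{k}}\Big)+O(N^{-K})\Bigg].
\end{multline}
\item[\rm(b)] Up to $O(N^{-K})$, the probability of $\mathbf n$ is the corresponding term of this sum divided by the whole sum. In particular $\mathbf n$ is asymptotically discrete Gaussian.
\item[\rm(c)] Let $f$ be real analytic near $\supp\mu$. There are $\sigma_f^2\ge0$, $\mathbf u_f\in\mathbb R^g$ and an affine map $m_f$ such that, for fixed real $z$,
\[
\mathbb E\,e^{iz(\sum f(\lambda_i)-N\int f\,d\mu)}
=e^{izm_f(\delta_N)-\frac12z^2\sigma_f^2}\;
\frac{\sum_{\mathbf n}e^{-\frac12\langle\mathbf q,\mathsf B\mathbf q\rangle+iz\langle\mathbf u_f,\mathbf q\rangle}}{\sum_{\mathbf n}e^{-\frac12\langle\mathbf q,\mathsf B\mathbf q\rangle}}+O(N^{-1}).
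\]
\end{enumerate}
\end{theorem}

The leading sum is a Riemann theta function with characteristic $-N\boldsymbol\epsilon-\mathbf e(\delta_N)$, and the corrections are combinations of its derivatives. If each block contains a single interval, then $g=0$. In that case $Z_N$ has no oscillating factor and linear statistics are Gaussian, however many intervals there are.

\subsection{The two-matrix model}

For the weight $\exp(-N\Tr(V(M_1)+W(M_2)-M_1M_2))$ the partition function is
\[
Z_N^{(2)}=\int\Delta(\Lambda)^2\Delta(\Lambda')^2e^{-N\sum V(\lambda_i)-N\sum W(\lambda_i')}I_N(\Lambda,\Lambda')\,d\Lambda\,d\Lambda' .
\]
We call this model regular if (R1) and (R3) hold for both matrices, with limits $\mu$ and $\nu$, and (R2) holds for $(\mu,\nu)$. Let $\ell$ and $\ell'$ be the numbers of intervals of $\mu$ and $\nu$. Each block contains equally many eigenvalues of the two matrices, and the total is $N$. This leaves $g=\ell+\ell'-r-1$ free occupation numbers $\mathbf n$.

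\begin{theorem}\label{thm:two}
In the regular case, Theorem~\ref{thm:main} holds for the two-matrix model with $g=\ell+\ell'-r-1$, with $\delta_N=0$, and with the prefactor $N^{-(g+2)/12}$. Part {\rm(c)} holds for $\sum f_1(\lambda_i)+\sum f_2(\lambda_i')$.
\end{theorem}

\subsection{About the proof}

By the Karlin--McGregor formula \cite{KM}, $I_N$ is the partition function of non-intersecting Brownian bridges. We cut the time interval into short slabs. Every connected piece of the liquid region in a slab then has one end without gaps.

For such a piece we expand the HCIZ integral (Proposition~\ref{prop:hciz}). As a function of one eigenvalue, the HCIZ determinant is an exponential sum. We move its zeros by an approximate backward heat flow until they can be compared with the zeros of an explicit contour integral. A maximum principle carries the comparison back to the starting point.

The pieces are then glued by a Laplace method, in which the theta function appears as the sum over occupation numbers.

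Several ideas are borrowed. Huang \cite{Hua} used the genus zero surface of the complex Burgers equation to construct an approximate drift for the bridges. Our steepest descent contours are those of Biane \cite{Bia}, and the argument that zeros become real is de Bruijn's \cite{dB}. The change of variables to the Gaussian ensemble, and the linearization of quadratic terms by a Gaussian integral, follow Shcherbina \cite{Sh1,Sh2}.

\subsection{Organization of the paper}

Section~\ref{sec:curve} treats spectral curves and proves Proposition~\ref{prop:exist}. Section~\ref{sec:hciz} analyses one piece. Theorems~\ref{thm:main} and \ref{thm:two} are proved in Section~\ref{sec:proof}. Section~\ref{sec:disc} returns to the even model and lists what remains open.

\section{The spectral curve}\label{sec:curve}

\subsection{Local theory}

After a real M\"obius transformation we have $S\subset(-1,1)$ and $T\subset\{|\zeta|>1\}$. The Herglotz representation gives $x(\zeta)=X(\zeta)$ and $y(\zeta)=Y(1/\zeta)$, where
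\begin{equation}\label{eq:XY}
X(\zeta)=x_0+\int\frac{\zeta\,\alpha(dv)}{1-v\zeta},\qquad
Y(\zeta)=y_0+\int\frac{\zeta\,\beta(du)}{1-u\zeta},
\end{equation}
and $\alpha,\beta$ are positive measures with compact support in $(-1,1)$. Definition~\ref{def:curve} says that $X(u)$ and $Y(v)$ have distributions $\mu$ and $\nu$ under
\[
\pi(du,dv)=(1-uv)^{-2}\beta(du)\alpha(dv).
\]

Both $X$ and $Y$ are univalent in the unit disc. Indeed, for fixed $\zeta,\zeta'$ in the disc, the argument of $(1-v\zeta)(1-v\zeta')$ varies by less than $\pi$ as $v$ runs over $[-1,1]$. We call the unit disc the $x$-disc and its exterior the $y$-disc. On them we define the holomorphic functions
\[
p_0(x)=y-G_\mu(x),\qquad b_0(y)=x-G_\nu(y).
\]
An integration by parts on the unit circle gives, for polynomials $F$,
\begin{equation}\label{eq:moments}
\int F'\,d\nu=\frac1{2\pi i}\oint F\big(G_\mu(x)+p_0(x)\big)\,dx .
\end{equation}

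A measure is \emph{near} $\mu$ if it is weakly close to $\mu$ and is supported close to the convex hull of $\supp\mu$. In this section and the next, convergence of measures has this meaning. A function of a measure is \emph{analytic} near $\mu$ if it is an analytic function of the Cauchy transform, viewed as a bounded holomorphic function outside a small neighbourhood of that hull.

\begin{lemma}\label{lem:local}
Fix a spectral curve for probability measures $(\mu,\nu)$. For Cauchy transforms close to $G_\mu,G_\nu$ there is a nearby pair $(X,Y)$ for which $p_0$ and $b_0$ are holomorphic in the two discs. It is locally unique up to M\"obius transformations, and it depends analytically on the data. If the data are probability measures, it is a spectral curve.
\end{lemma}

\begin{proof}
Choose $\varrho<1$ so that $\alpha$ and $\beta$ are supported in $(-\varrho,\varrho)$, and put
\[
\mathsf Lf(\zeta)=\frac1{2\pi i}\oint_{|v|=\varrho}\frac{\zeta f(v)}{1-v\zeta}\,dv .
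\]
We solve
\begin{equation}\label{eq:ift}
X-X(0)=\kappa\,\mathsf L(G_\nu\circ Y),\qquad Y-Y(0)=\mathsf L(G_\mu\circ X)
\end{equation}
for $X,Y$ in the disc algebra and a scalar $\kappa$. These equations say that $x-\kappa G_\nu(y)$ and $y-G_\mu(x)$ are holomorphic in their discs. Since $\oint d(xy)=0$, every solution has $\kappa=1$.

The operator $\mathsf L$ is compact, so the linearization is Fredholm of index $3$. For an element of its kernel put $\omega=\delta y\,dx-\delta x\,dy$. Then $\omega$ is holomorphic in the $x$-disc, and $\omega+\delta\kappa\,G_\nu(y)dy$ is holomorphic in the $y$-disc. The residue theorem gives $\delta\kappa=0$, and then $\omega=0$.

Hence $\delta x/x'=\delta y/y'$ is a holomorphic vector field on the sphere. The kernel therefore has dimension $3$, and the linearization is onto. Fix $X(0),X'(0),X''(0)$ and apply the implicit function theorem. For positive data, \eqref{eq:ift} gives \eqref{eq:XY} with positive $\alpha,\beta$.
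\end{proof}

The contour in $\mathsf L$ can be shrunk towards the supports. So $x$ and $y$ depend analytically on the data on every compact set that avoids the arc of $T$, respectively of $S$.

\subsection{Proof of Proposition~\ref{prop:exist}}

If $\nu=\delta_0$, then $x=\zeta$, $y=G_\mu(\zeta)$ is a spectral curve. By translation and symmetry we may assume that neither measure is a point mass. Let $\nu^\theta$ be the image of $\nu$ under $a\mapsto\theta a$. We show that the curve for $\theta=0$ continues to all $\theta\in[0,1]$. By Lemma~\ref{lem:local}, it suffices to prove compactness for $\theta$ bounded away from $0$.

Normalize the hulls of $\supp\alpha$ and $\supp\beta$ to be $[-\tanh L,\tanh L]$. Put $u=\tanh\sigma$ and $v=\tanh\sigma'$, and absorb a factor $\cosh^2$ into $\alpha$ and $\beta$. Then
\[
\pi=\frac{\beta(d\sigma)\alpha(d\sigma')}{\cosh^2(\sigma-\sigma')},\qquad
P(\sigma):=\frac{dX}{d\sigma}=\int\frac{\alpha(d\sigma')}{\cosh^2(\sigma-\sigma')},
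\]
and there is a similar formula for $Q=dY/d\sigma'$. Both $\log P$ and $\log Q$ are $2$-Lipschitz, and $\int_{-L}^L(P+Q)$ is bounded.

Suppose $L\ge1$. For an interval $I\subset[-L,L]$ of length one and $\sigma\in I$,
\begin{equation}\label{eq:strip}
|X(I)|\asymp P(\sigma),\quad |Y(I)|\asymp Q(\sigma),\quad
\mu(X(I))+\nu^\theta(Y(I))\le CP(\sigma)Q(\sigma).
\end{equation}
At $\sigma=\pm L$, thickness gives $P^{3/2}+Q^{3/2}\le CPQ$. Hence $P,Q\ge c$ there.

Suppose that $P(\sigma)$ and $Q(\sigma)$ are both small at some $\sigma$. Then $X(\sigma)$ is not close to the ends of the hull of $\mu$. By \eqref{eq:strip} and thickness it is in or close to a gap, so the $\mu$-mass below $X(\sigma)$ is close to a gap level. The same holds for $Y(\sigma)$ and $\nu^\theta$.

These two masses differ by at most the $\pi$-mass of pairs on opposite sides of $\sigma$, which is $O(P(\sigma)Q(\sigma))$. This is impossible, because there is no common gap level. Thus $P+Q\ge c$ on $[-L,L]$, and $L$ is bounded.

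Since $\pi$ has mass one, $L$ is also bounded below, and the masses of $\alpha$ and $\beta$ are bounded on both sides. The curves therefore form a compact family. \qed

\subsection{Slices and pieces}

The two arcs of $\overline{\mathbb R}$ between the hulls of $S$ and $T$ are called the \emph{outer arcs}. Put $m=-\Im y/\Im x$, so that $\tau=1/(1+m)$. Near $S$ we have $m=\int|x-a|^{-2}d\mu(a)+O(1)$. For thick measures, $\tau$ is therefore continuous on $\overline{\mathbb H}$, with $\tau=0$ on $S$ and $\tau=1$ on $T$. Define measures $\rho_t$ by $\rho_0=\mu$, $\rho_1=\nu$ and
\[
\pi\rho_t(\xi_t(\zeta))=\Im(x-y)(\zeta)\qquad\text{for }\tau(\zeta)=t .
\]

\begin{lemma}\label{lem:slices}
Let $\mu$ and $\nu$ be thick.
\begin{enumerate}
\item[\rm(a)] The map $\zeta\mapsto(\tau,\xi_\tau)$ embeds $\mathbb H$ in the strip $(0,1)\times\mathbb R$. On the real line, $\tau$ has one critical point in each gap of $S$, a maximum, one in each gap of $T$, a minimum, and none on the outer arcs.
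\item[\rm(b)] If $t\in(0,1)$ is not a merging or splitting time, then $\rho_t$ is regular. It has one gap for each merging time larger than $t$ and one for each splitting time smaller than $t$.
\item[\rm(c)] Let $\mathcal D$ be a component of $\{t<\tau<t'\}$, called a \emph{piece}, and let $h=t'-t$. Then $\mathcal D$ is simply connected. After composition with a conformal map $\mathbb H\to\mathcal D$, the pair $(\xi_t,\xi_{t'}/h)$ is a spectral curve for the two ends of the piece, the second one dilated by $1/h$. If $[t,t']$ contains no merging time, the end at $t$ has no gap. If it contains no splitting time, the end at $t'$ has no gap.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Move a point of each outer arc to $0$ and $\infty$, so that $S\subset(0,\infty)$ and $T\subset(-\infty,0)$. For real $\xi$, the Herglotz representations give
\[
\zeta(\xi_t(\zeta)-\xi)=C\zeta-H(\zeta),
\]
with $C$ real and $H$ a nonconstant Herglotz function. By the Denjoy--Wolff theorem, $\xi_t-\xi$ has at most one zero which either lies in $\mathbb H$ or is real and multiple. A zero in $\mathbb H$ is simple. This gives the embedding.

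On the real line $\xi_t'=(x'-y')(\tau-t)$. A critical point of $\tau$ is thus a triple zero of some $\xi_t-\xi$. There $\zeta\xi_t'''=-H'''<0$, so $\tau''$ has the sign of $-\zeta$. The points $0$ and $\infty$ were arbitrary on the outer arcs, and the rest of (a) follows.

(b) The level set $\{\tau=t\}$ is the zero set of the harmonic function $\Im\xi_t$. By (a) and the maximum principle, it is a finite union of analytic arcs with real endpoints. The function $\xi_t$ maps them onto disjoint intervals. At the endpoints $\xi_t'$ and $\Im(x-y)$ vanish simply, which gives the square roots. Counting endpoints gives the number of gaps.

(c) We have $\mathcal D\subset\{\Im\xi_t>0>\Im\xi_{t'}\}$, and the maximum principle shows that $\mathcal D$ is simply connected. By (a) it is a domain in the strip between times $t$ and $t'$, so its two ends lie on disjoint arcs of its boundary.

On $\partial\mathcal D$, the function $\xi_t$ is real except on the end at $t'$, where $\Im\xi_t=\pi h\rho_{t'}$. Similarly $\xi_{t'}$ is real except on the end at $t$, where $\Im\xi_{t'}=-\pi h\rho_t$. Schwarz reflection gives Definition~\ref{def:curve}. When $t=0$ or $t'=1$, the condition at that end is inherited from the original curve.

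Finally, two consecutive arcs of the end at $t$ are joined by a real arc on which $\tau$ has a maximum in $(t,t')$. The other end is treated in the same way.
\end{proof}

\section{Asymptotics of one piece}\label{sec:hciz}

In this section $A$ and $Z$ are real diagonal matrices, with entries $a_i$ and $z_i$ and empirical measures $\mu_A$ and $\nu_Z$.

\begin{proposition}\label{prop:hciz}
Let $\mu,\nu$ be thick probability measures, and let $\supp\mu$ be an interval of positive length. There are functions $F_k$, analytic near $(\mu,\nu)$, such that for every $K$
\[
\log I_N(A,Z)=\sum_{k<K}N^{2-k}F_k(\mu_A,\nu_Z)+O(N^{2-K}),
\]
uniformly for $(\mu_A,\nu_Z)$ in a neighbourhood of $(\mu,\nu)$. Under displacements of $\mu$ and $\nu$ by vector fields $v$ and $w$, the derivative of $F_0$ is $\int p_0v\,d\mu+\int b_0w\,d\nu$. Here $p_0,b_0$ may be computed from any spectral curve for $(\mu,\nu)$.
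\end{proposition}

Until Section~\ref{sub:integrate} we fix a spectral curve for $(\mu,\nu)$, and $Z$ has only $N-1$ entries. We consider any sequence with $\mu_A\to\mu$ and $\nu_Z\to\nu$. By continuity we may take the $a_i$ distinct and the $z_i$ distinct. Our aim is to prove, for every $K$,
\begin{equation}\label{eq:key}
b^*(\eta):=\frac1N\partial_\eta\log I_N(A,Z\cup\eta)=\sum_{k<K}N^{-k}b_k(\eta)+O(N^{-K})
\end{equation}
on a real neighbourhood of the hull of $\nu$. The functions $b_k$ are constructed next.

\subsection{The formal solution}

For a formal series $\mathcal A=\sum\hbar^k\mathcal A_k(x)$, the saddle point method defines a series $\mathcal B(\eta)$ by
\[
\int e^{(x\eta+\mathcal A(x))/\hbar}dx\sim\sqrt{2\pi\hbar}\,e^{\mathcal B(\eta)/\hbar}.
\]
We use the saddle $x=x(\zeta)$ for $\eta=y(\zeta)$, $|\zeta|=1$. We look for series $p=\sum\hbar^kp_k(x)$ and $b=\sum\hbar^kb_k(\eta)$, holomorphic in the $x$-disc and the $y$-disc respectively, such that
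\begin{equation}\label{eq:formal}
\mathcal A'=-G_\mu-p,\qquad \mathcal B'=(1-\hbar)G_\nu+b .
\end{equation}
At order zero this is the spectral curve. At order $k\ge1$ it reads
\begin{equation}\label{eq:cousin}
p_k\,dx+b_k\,dy=\omega_k .
\end{equation}
Here $\omega_1=G_\nu(y)dy-\frac12d\log(dy/dx)$. For $k\ge2$, $\omega_k$ is the differential of a polynomial in lower order terms, their derivatives, and $dx/dy$.

Every $\omega_k$ has period zero on the unit circle. For $k=1$ the two terms contribute $-2\pi i$ and $2\pi i$. Splitting the Laurent series therefore solves \eqref{eq:cousin}, and the solution is unique.

By Lemma~\ref{lem:local}, $p_k$ and $b_k$ depend analytically on the measures. Equation \eqref{eq:cousin} also continues $p_k$ to any domain that contains $S$, avoids the arc of $T$, and on which $x$ is univalent. We write $p^K,b^K$ for the series truncated after order $K$, with $\hbar=1/N$ and data $(\mu_A,\nu_Z)$.

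\subsection{The flow of zeros}

Let $Z(s)$ solve
\begin{equation}\label{eq:flow}
\dot z_i=\frac1N\sum_{j\ne i}\frac1{z_i-z_j}+b^K(z_i),\qquad Z(0)=Z,
\end{equation}
where $b^K$ is always computed from the current configuration. The repulsion prevents collisions. Put
\[
G=\frac1N\sum_i\frac1{\eta-z_i},\qquad q=G+b^K .
\]

\begin{lemma}\label{lem:burgers}
Along the flow, uniformly on compact subsets of the domains of $b_k$ and $p_k$,
\begin{equation}\label{eq:burgers}
\partial_sq+qq'+\frac1{2N}q''=O(N^{-K}),\qquad \partial_sp^K=x+O(N^{-K}).
\end{equation}
\end{lemma}

\begin{proof}
With $\hbar=1/N$, $\nu=\nu_Z$ and $b=b^K$, equation \eqref{eq:flow} gives
\[
\partial_sG=-\partial_\eta\Big[\frac12G^2+\frac\hbar2G'+(1-\hbar)\int\frac{b(z)}{\eta-z}\,d\nu(z)\Big].
\]
Read this as a formal vector field on Cauchy transforms, with the full series $b$. Put
\[
W=\partial_s\mathcal B+\tfrac12\mathcal B'^2+\tfrac\hbar2\mathcal B'',\qquad U=\partial_s\mathcal A+\tfrac12x^2 .
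\]
The singular terms cancel in $W$, which is therefore holomorphic in the $y$-disc. The series $U$ is holomorphic in the $x$-disc.

Differentiating under the formal integral shows that $W$ is the average of $U$ against the weight $e^{(x\eta+\mathcal A)/\hbar}$. So the lowest order terms of $W$ and $U$ agree on the unit circle, and are constant by Liouville's theorem. Subtract the constant and repeat. This gives $W'=U'=0$ to all orders, and truncation yields \eqref{eq:burgers}.
\end{proof}

Apply Lemma~\ref{lem:slices}(c) with $t=0$ and $t'=1/(1+s)$. The pair $(x,y+sx)$ on $\Omega_s=\{m>s\}$ is a spectral curve for $(\mu,\nu_s)$, where $\nu_s$ is a dilation of $\rho_{t'}$. Its function $p_0$ is the original one plus $sx$. These curves depend continuously on $s$, by Carath\'eodory's kernel theorem. The endpoints of the hull of $\nu_s$ are the values of $y+sx$ at the two points of the outer arcs where $m=s$. We define $b^K$ along \eqref{eq:flow} by applying Lemma~\ref{lem:local} to these curves.

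\begin{lemma}\label{lem:track}
On every bounded time interval the flow exists for large $N$, and $\nu_{Z(s)}\to\nu_s$ uniformly.
\end{lemma}

\begin{proof}
Stop the flow when it leaves a small neighbourhood of $\nu_s$. Until then, \eqref{eq:burgers} and \eqref{eq:moments} show that all moments of $\nu_{Z(s)}$ converge to those of $\nu_s$. It remains to control the extreme points.

Fix $s$, and a point $\zeta_0$ with $m(\zeta_0)>s$ on the outer arc to the right of $S$. Let $\dot\eta=q(\cdot,\eta)$ with $\eta(0)=y(\zeta_0)$. To the right of all $z_i$ we have $G''>0$. So \eqref{eq:burgers} shows that $q$ increases at rate at most $C/N$ along this trajectory, and $q\le x(\zeta_0)+o(1)$ on it.

The trajectory therefore stays in the domain of $b^K$. It cannot meet the largest $z_i$, where $q=+\infty$. Hence
\[
\max_iz_i(s)\le y(\zeta_0)+sx(\zeta_0)+o(1).
\]
Let $m(\zeta_0)\downarrow s$, and argue in the same way on the left. The flow is never stopped.
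\end{proof}

\subsection{An exact solution for large times}

Take $s_0$ so large that $\Omega_{s_0}$ lies in a small neighbourhood of $S$, where we use $x=u+iv$ as a coordinate. In this subsection $p_0$ and $p^K$ are taken at time $0$, unless stated otherwise. Put
\[
\Xi_s(x)=sx+G_{\mu_A}(x)+p_0(x),\qquad m_N=-\Im\Xi_0/v,\qquad \Gamma_s=\{m_N=s\}.
\]
Let $M_4=\int|x-a|^{-4}d\mu_A(a)$. By the Cauchy--Schwarz inequality, $M_4\ge(m_N-C)^2$ is large on $\Gamma_s$ for $s\ge s_0$. A direct computation on $\Gamma_s$ gives
\[
\frac{\partial m_N}{\partial(v^2)}=-M_4+O(1),\qquad \Re\Xi_s'=v^2(2M_4+O(1)).
\]
By thickness, $\Gamma_s$ stays at a positive distance from the hull of $\mu$. It is a smooth Jordan curve whose upper half is a graph over $u$. Near its two real points $|\Im\Xi_s'|\asymp|v|$. The function $\Xi_s$ is real on $\Gamma_s$, and there
\begin{equation}\label{eq:slope}
\frac{d\Xi_s}{du}=\frac{|\Xi_s'|^2}{\Re\Xi_s'}\ge c_0>0 .
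\end{equation}
So $\Xi_s$ maps the upper half of $\Gamma_s$ onto an interval $J_s$. On $J_s$, the formula $\varrho_s=v/\pi$ defines a regular density, which converges to $\nu_s$.

Fix $s_0<s_1<s_2$ with $s_2-s_0\le c_0/2$ small, and let $s\in[s_0,s_1]$. By \eqref{eq:slope}, $\gamma_s=\Xi_s(\Gamma_{s_2})$ is a Jordan curve around $J_s$. By the argument principle, $\Xi_s$ maps the annulus between $\Gamma_s$ and $\Gamma_{s_2}$ conformally onto the region between $J_s$ and $\gamma_s$. Call the inverse map $x_*(\eta)$. Its jump shows that $x_*-G_{\varrho_s}$ is holomorphic across $J_s$.

Define
\begin{equation}\label{eq:psi}
\psi(s,\eta)=\frac1{2\pi i}\oint\exp\Big(N\Big(x\eta-\frac{sx^2}2-\int^xp^K\Big)\Big)\frac{dx}{\prod_i(x-a_i)} ,
\end{equation}
where the contour surrounds the $a_i$. This is a real linear combination of the functions $e^{Na_i\eta}$, and $\partial_s\psi=-\psi''/(2N)$.

\begin{lemma}\label{lem:saddle}
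Inside $\gamma_s$ the function $\psi$ has $N-1$ zeros $\tilde z_i$, all within $N^{-1/10}$ of $J_s$. Write $\psi'/(N\psi)=\tilde G+\tilde b$, with $\tilde G=\frac1N\sum(\eta-\tilde z_i)^{-1}$. Then $\tilde G=G_{\varrho_s}+O(N^{-1/2})$ at distance at least $N^{-1/10}$ from $J_s$. Moreover
\begin{equation}\label{eq:weak}
\tilde G-G=O(N^{-K})\ \text{ on }\gamma_s,\qquad \tilde b-b^K=O(N^{-K})\ \text{ inside }\gamma_s .
\end{equation}
\end{lemma}

\begin{proof}
The phase $\Phi$ of the integrand satisfies $\Phi'=\eta-\Xi_s$. Let $x_*=x_*(\eta)\in\Gamma_{s+\varepsilon}$, and integrate over $\Gamma_{s+\varepsilon}$. On this curve
\[
\Phi(x)-\Phi(x_*)=-\int_{x_*}^x\big(\Xi_{s+\varepsilon}-\Xi_{s+\varepsilon}(x_*)\big)dx+\frac\varepsilon2(x-x_*)^2 .
\]
By \eqref{eq:slope}, the real part of the first term is at most $-c_0(u-u_*)^2/2$. Since $\varepsilon\le c_0/2$,
\[
\Re\big(\Phi(x)-\Phi(x_*)\big)\le-\frac\varepsilon2|x-x_*|^2 .
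\]
The Gaussian approximation at $x_*$ thus has relative error $O(N^{-1/2}\varepsilon^{-2}\log^4N)$. Also $\operatorname{dist}(\eta,J_s)\le C\varepsilon$. At distance at least $\frac12N^{-1/10}$ from $J_s$, it follows that $\psi\ne0$ and $\log\psi=N\Phi(x_*)+O(\log N)$. Cauchy's estimate gives $\psi'/(N\psi)=x_*+O(N^{-1/2})$.

For $\eta$ near $\gamma_s$, use \eqref{eq:burgers} to replace $p^K+sx$ in \eqref{eq:psi} by the value of $p^K$ at time $s$. This is legitimate, because $p_k$ continues to a neighbourhood of $\Gamma_{s_2}$ at all times up to $s_1$. The replacement multiplies $\psi$ by $1+O(N^{-K+1})$. Running the argument of Lemma~\ref{lem:burgers} with its sharp error $O(N^{-K-1})$ improves this to $1+O(N^{-K})$.

By \eqref{eq:formal}, the saddle point expansion of the new integral gives $\psi'/(N\psi)=q+O(N^{-K})$ near $\gamma_s$. The argument principle then gives the number of zeros. The remaining claims follow by splitting into parts holomorphic inside and outside $\gamma_s$.
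\end{proof}

\subsection{Comparison of the zeros}

The estimate \eqref{eq:weak} only compares the two sets of zeros from a distance. The flow turns it into an estimate for each zero.

\begin{lemma}\label{lem:contract}
At time $s_1$ the $\tilde z_i$ are real and, in increasing order, $\max_i|z_i-\tilde z_i|=O(N^{-\kappa K})$. The constant $\kappa>0$ does not depend on $K$.
\end{lemma}

\begin{proof}
The heat equation does not allow a multiple zero to persist. So the $\tilde z_i$ are simple except at finitely many times, and they solve \eqref{eq:flow} with $\tilde b$ in place of $b^K$.

\emph{The zeros become real.} Let $z$ be a zero with maximal imaginary part $h>0$. Every other zero contributes a nonpositive term to $\Im\dot z$. A zero $\tilde z_j$ with $\Im\tilde z_j\le0$ contributes at most $-h/(N|z-\tilde z_j|^2)$, and $\bar z$ contributes $-1/(2Nh)$.

At $\eta=\Re z+3iN^{-1/10}$, Lemma~\ref{lem:saddle} gives $-\Im\tilde G\ge cN^{-1/20}$. Hence $\frac1N\sum_j|\eta-\tilde z_j|^{-2}\ge cN^{1/20}$. Since $|z-\tilde z_j|\le C|\eta-\tilde z_j|$, we obtain
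\[
\frac{d}{ds}h^2\le-\frac cN-cN^{1/20}h^2 .
\]
So all zeros are real after a time $o(1)$, and they remain real.

\emph{The zeros approach each other.} Put $u_j=z_j-\tilde z_j$ and $D=\max|u_j|$. Both empirical measures converge to $\nu_s$, whose support is an interval, so $D=o(1)$. Suppose that $u_i=D$; the case $u_i=-D$ is the same. Then
\begin{equation}\label{eq:Ddot}
\dot u_i=-\frac1N\sum_{j\ne i}\frac{u_i-u_j}{(z_i-z_j)(\tilde z_i-\tilde z_j)}+O(D+N^{-K}).
\end{equation}
Rescale $J_s$ to $[-1,1]$. Let $d=O(\log N)$ be a large integer with $D\le d^{-10}$. Using the Chebyshev polynomial $T_d$, put
\[
k(\eta)=\Big(\frac{T_d(\eta)-T_d(\tilde z_i)}{\eta-\tilde z_i}\Big)^2,\qquad
k_j=\int_0^1k(\tilde z_j+tu_j)\,dt .
\]
Within $2d^{-10}$ of $[-1,1]$, Markov's inequality gives $k\le C(|\eta-\tilde z_i|+d^{-2})^{-2}$ and $|k'|\le Cd^6$. Therefore
\[
\frac1{(z_i-z_j)(\tilde z_i-\tilde z_j)}\ge ck_j .
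\]

Next we use the identity
\[
\frac{T_d(\eta)-T_d(z)}{\eta-z}=U_{d-1}(\eta)+2\sum_{l=1}^{d-1}T_l(z)U_{d-1-l}(\eta).
\]
The $U_l$ are orthonormal for the semicircle law, and $T_l^2+T_{2l}^2\ge7/16$ on $\mathbb R$. So $\int k\varrho_s\ge cd$. A contour integral at distance $d^{-2}$ and Lemma~\ref{lem:saddle} give $\frac1N\sum k_j\ge cd$.

If $f'=k$, then \eqref{eq:weak} gives
\[
\frac1N\sum_jk_ju_j=\frac1N\sum_j\big(f(z_j)-f(\tilde z_j)\big)=O(e^{C_1d}N^{-K}).
\]
All the differences $u_i-u_j$ are nonnegative, so \eqref{eq:Ddot} implies
\[
\dot D\le-c_1dD+O(e^{C_1d}N^{-K}).
\]
The constants $c_1,C_1$ depend only on the limiting curve. Let $d_*=\lfloor K\log N/(2C_1)\rfloor$, and take $d=\min(\lfloor D^{-1/10}\rfloor,d_*)$. Then $D$ falls below $d_*^{-10}$ in a time $o(1)$. From then on $\dot D\le-c_1d_*D+O(N^{-K/2})$, which proves the lemma.
\end{proof}

By the HCIZ formula, the combination of the functions $e^{Na_i\eta}$ that vanishes at $N-1$ given real points $Z$ is a multiple of
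\[
\mathsf D(Z,\eta)=\Delta(Z\cup\eta)\,I_N(A,Z\cup\eta).
\]
Hence $\tilde b$ at time $s_1$ is exactly the function $b^*$ of the configuration $(\tilde z_i)$. The second derivatives of $\log I_N$ are covariances, and are $O(N^2)$. So Lemma~\ref{lem:contract} and \eqref{eq:weak} give
\begin{equation}\label{eq:base}
e(s_1,\eta)=O(N^{2-\kappa K}),\qquad\text{where } e=b^*-b^K\text{ is computed from }Z(s),
\end{equation}
on compact real sets inside $\gamma_{s_1}$.

\subsection{The maximum principle}

Put $k_i(\eta)=\partial_\eta\partial_{z_i}\log|\mathsf D|$, and let $Z_i=Z\setminus z_i$. The exponential sums that vanish on $Z_i$ form a two-dimensional space. As a function of $(z_i,\eta)$, $\mathsf D$ is a $2\times2$ determinant in this space. The Wronskian identity for such determinants gives
\begin{equation}\label{eq:ki}
k_i(\eta)=\frac{I_N(A,Z_i\cup\{\eta,\eta\})\,I_N(A,Z_i\cup\{z_i,z_i\})}{(\eta-z_i)^2\,I_N(A,Z\cup\eta)^2}>0 .
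\end{equation}
Let $q^*=\mathsf D'/(N\mathsf D)=G+b^*$. A common translation of $Z$ and $\eta$ multiplies $\mathsf D$ by an exponential, so $Nq^{*\prime}=-\sum_ik_i$.

The functions $\mathsf D$ and $\partial_{z_i}\mathsf D$ form a basis of the exponential sums. Expand $\mathsf D''$ in this basis, and find the coefficients by evaluating at the $z_i$. Along \eqref{eq:flow} the result is
\[
\partial_s\mathsf D+\frac1{2N}\mathsf D''=-\sum_ie(z_i)\,\partial_{z_i}\mathsf D+c(s)\mathsf D .
\]
Divide by $\mathsf D$, differentiate in $\eta$, and subtract \eqref{eq:burgers}. Using $Nq^{*\prime}=-\sum k_i$, we obtain
\begin{equation}\label{eq:maxp}
\partial_se+qe'+\frac1{2N}e''+\frac1N\sum_ik_i(\eta)\big(e(z_i)-e(\eta)\big)=O(N^{-K}).
\end{equation}
At $\eta=z_i$ the two singular terms combine into $e''/(2N)$ plus a multiple of $e'$. By \eqref{eq:ki}, the operator in \eqref{eq:maxp} obeys the maximum principle.

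To localize, choose $\zeta_\pm$ on the outer arcs with $s_1<m(\zeta_\pm)<s_2$. For small $\delta>0$ put
\[
\lambda_\pm(s)=y(\zeta_\pm)+sx(\zeta_\pm)\pm\delta .
\]
For $0\le s\le s_1$, the interval $[\lambda_--\delta,\lambda_++\delta]$ lies in the domain of $b^K$, and all the $z_i$ lie in $(\lambda_-,\lambda_+)$. The limit of $q$ decreases to the right of the hull, and equals $x(\zeta_+)=\dot\lambda_+$ at $\lambda_+-\delta$. So $q\le\dot\lambda_+-c$ on $[\lambda_+,\lambda_++\delta]$. The symmetric inequality holds on the left.

Let
\[
\chi=C_2\big[(\eta-\lambda_+)_+^{K+1}+(\lambda_--\eta)_+^{K+1}\big].
\]
Then $\partial_s\chi+q\chi'+\chi''/(2N)\le CN^{-K}$. Since $|b^*|\le\|A\|$, we can choose $C_2$ so that $\chi>|e|$ at the endpoints $\lambda_\pm\pm\delta$.

For large $C_3$, equation \eqref{eq:maxp} shows that $\pm e-\chi-C_3N^{-K}(s_1-s)$ has no positive maximum at a time $s<s_1$. With \eqref{eq:base} this gives $e(0,\eta)=O(N^{2-\kappa K})$ on $[\lambda_-(0),\lambda_+(0)]$. As $K$ is arbitrary, \eqref{eq:key} follows.

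\subsection{Proof of Proposition~\ref{prop:hciz}}\label{sub:integrate}

Now $Z$ has $N$ entries. The proof of Proposition~\ref{prop:exist} gives a continuous family of curves for $(\mu,\nu^\theta)$, $0\le\theta\le1$. We have proved \eqref{eq:key} along every convergent sequence. By compactness it is uniform in $\theta$, and in a neighbourhood of $(\mu,\nu)$.

Apply \eqref{eq:key} to $\theta Z\setminus\theta z_j$ at $\eta=\theta z_j$. Removing $z_j$ changes $\nu_Z$ by $(\nu_Z-\delta_{z_j})/(N-1)$. Taylor's formula in the measure gives
\[
\partial_\theta\log I_N(A,\theta Z)=\sum_{k<K}N^{2-k}\int z\,c_k(\theta z)\,d\nu_Z(z)+O(N^{2-K}).
\]
Here $c_0=b_0$, and each $c_k$ is analytic in its argument and in the two measures. Integration over $\theta$ gives the expansion, since $I_N(A,0)=1$. The derivative of $F_0$ in $\nu$ is given by \eqref{eq:key}.

For the derivative in $\mu$, let $\delta_1$ displace $\mu$ by $v$ and let $\delta_2$ displace $\nu$ by $w$. Put $\omega_j=\delta_jy\,dx-\delta_jx\,dy$. Then
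\[
\omega_j=(\delta_jG_\mu+\delta_jp_0)\,dx=-(\delta_jG_\nu+\delta_jb_0)\,dy .
\]
Let $\Omega_j$ be a primitive of $\omega_j$. In the identity $\oint\Omega_2\omega_1=-\oint\Omega_1\omega_2$, evaluate the left side in the $x$-disc and the right side in the $y$-disc. This gives
\[
\int(\delta_2p_0)\,v\,d\mu=\int(\delta_1b_0)\,w\,d\nu .
\]
Take $\delta_2=\partial_\theta$ and integrate from $\theta=0$, where $p_0=0$. We obtain the derivative in $\mu$.

Finally, by \eqref{eq:key}, any two curves for $(\mu,\nu)$ have the same $b_0$. So $x-y$, regarded as a function on the liquid region through Lemma~\ref{lem:slices}(a), is the same for both curves on an open set. It is real analytic in the interior, and its imaginary part vanishes exactly on the boundary. The two curves therefore coincide. \qed

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:two}}\label{sec:proof}

\subsection{Slicing the integral}

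Let $\mathsf p_h(x,x')=(N/2\pi h)^{1/2}e^{-N(x-x')^2/2h}$, and put
\[
\mathsf z(n)=\int_{u_1<\dots<u_n}\Delta(u)^2e^{-n\sum u_i^2/2}du=(2\pi)^{n/2}n^{-n^2/2}\prod_{j<n}j!\,.
\]
By the expansion of the Barnes function, $\log\mathsf z(n)$ is $-\frac1{12}\log n$ plus a series in the powers $n^2,n,1,n^{-2},\dots$. For $n$-point configurations the HCIZ formula reads
\begin{equation}\label{eq:km}
\det\mathsf p_h(X,X')=\frac{(N/nh)^{n^2/2}}{\mathsf z(n)}\,e^{-\frac N{2h}(|X|^2+|X'|^2)}\,\Delta(X)\Delta(X')\,I_n\Big(X,\frac N{nh}X'\Big).
\end{equation}
Choose times $0=t_0<\dots<t_L=1$, and put $h_k=t_k-t_{k-1}$, $X_0=\Lambda$ and $X_L=A$. The semigroup property gives
\begin{equation}\label{eq:chain}
Z_N=\frac{\mathsf z(N)e^{\frac N2\Tr A^2}}{\Delta(A)}\int\Delta(\Lambda)e^{-N\sum(V(\lambda_i)-\lambda_i^2/2)}\prod_{k=1}^L\det\mathsf p_{h_k}(X_{k-1},X_k)\,dX_0\cdots dX_{L-1}.
\end{equation}
If $A$ has multiple eigenvalues, this is understood as a limit.

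Let $\rho_t$ be the sum of the slices of all the blocks. First put a short slab around each merging or splitting time, and then subdivide the remaining time finely. By (R2) and Lemma~\ref{lem:slices} we can arrange the following.
\begin{itemize}
\item Each $\rho_{t_k}$ with $k<L$ is regular. We call its intervals \emph{cuts}.
\item Each piece has an end that consists of a single cut.
\item At both ends of the $k$th slab, different pieces are more than $10\sqrt{h_k}$ apart.
\end{itemize}

Call a configuration \emph{admissible} if its points are close to the cuts, its empirical measures are close to the $\rho_{t_k}$, and each piece has equally many points at its two ends. Every gap persists up to time $0$ or time $1$. So the number $n_j$ of points near each cut $j$ is an affine function of $\mathbf n$ and $\delta_N$.

On admissible configurations,
\begin{equation}\label{eq:factor}
\det\mathsf p_{h_k}(X_{k-1},X_k)=(1+O(e^{-cN}))\prod_{\text{pieces }\mathcal D}\det\mathsf p_{h_k}(X_{k-1}^{\mathcal D},X_k^{\mathcal D}).
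\end{equation}
Indeed, the ratio of the two sides is the probability that independent groups of non-intersecting bridges avoid each other. Each group consists of the eigenvalues of a Hermitian Brownian bridge added to a convex combination of two matrices with the given spectra. That bridge has norm at most $3\sqrt{h_k}$, except with probability $e^{-cN}$.

Apply \eqref{eq:km} and Proposition~\ref{prop:hciz} to each factor in \eqref{eq:factor}. Every cut then carries the square of its own Vandermonde determinant. All other factors in \eqref{eq:chain} are analytic in the empirical measures of the cuts and of $A$.

Let $\sigma$ be the semicircle law on $[-2,2]$. Since the slices are regular, there are increasing analytic maps $\phi_j$ that send $\sigma$ to the normalized restriction of the slice to cut $j$. Substitute $x=\phi_j(u)$. The Jacobian and the change in the Vandermonde factor combine into
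\[
\exp\sum_{i,i'}\log\frac{\phi_j(u_i)-\phi_j(u_{i'})}{u_i-u_{i'}},
\]
which is again analytic. Put $w_j=\sum_i\delta_{u_i}-n_j\sigma$, $w=(w_j)$ and $\mathbf n'=\mathbf n-N\boldsymbol\epsilon$. Up to a factor $1+O(N^{2-K})$, the admissible part of \eqref{eq:chain} becomes
\begin{equation}\label{eq:gue}
N^{-\frac{g+1}{12}}\sum_{\mathbf n}\mathbb E\Big[\exp\Big(\sum_{k<K}N^{2-k}\mathcal G_k\Big(\frac wN,\frac{\mathbf n'}N,\frac{\delta_N}N\Big)\Big)\mathbf 1_{\rm adm}\Big].
\end{equation}
The expectation is over independent GUE matrices of sizes $n_j$, and the $\mathcal G_k$ are analytic near $0$.

The power of $N$ comes from the factors $\mathsf z$. There is one in the numerator of \eqref{eq:chain}, one for each cut, and an inverse one for each piece. The pieces outnumber the cuts at positive times by $r$. The net number of factors is thus $1+\ell-r=g+1$.

\subsection{The energy}

Write $\Sigma(\rho)=\iint\log|x-x'|\,d\rho\,d\rho$. Let $\mathcal K_{\mathcal D}$ be the leading term of $N^{-2}\log\det\mathsf p_h$ for the piece $\mathcal D$, as a function of its two ends. In the last slab we omit the factor $\Delta(A^{\mathcal D})$. Up to a constant, the energy of \eqref{eq:chain} is
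\[
\mathcal J=-\frac12\Sigma(\rho_0)+\int\Big(V-\frac{x^2}2\Big)d\rho_0-\sum_{\mathcal D}\mathcal K_{\mathcal D},
\]
where the slices are now variables. We call the slices given by the spectral curves the \emph{base point}.

For a single cut put $\|w\|_*^2=\sum_{l\ge1}\frac4l\,w(T_l(\cdot/2))^2$, and add these up over the cuts. The form $\frac12\|w\|_*^2$ is the quadratic part of the GUE energy. Let $\mathcal J''(w,\mathbf n')$ be the second derivative of $\mathcal J$ at the base point, in the direction that changes the measure on cut $j$ by the image under $\phi_j$ of $w_j$ plus the appropriate multiple of $\sigma$. Then $\mathcal J''-\|w\|_*^2$ is given by analytic kernels.

\begin{lemma}\label{lem:energy}
At the base point, $\mathcal J$ is stationary under displacements of the slices at positive times, and $\mathcal J''\ge c(\|w\|_*^2+|\mathbf n'|^2)$.
\end{lemma}

\begin{proof}
Displace the earlier end of a piece at a point $\xi$. By \eqref{eq:km}, Proposition~\ref{prop:hciz} and Lemma~\ref{lem:slices}(c), the gradient of $\mathcal K_{\mathcal D}$ is
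\[
\Re(\xi_{t'}-\xi)/h=\Re(y-x).
\]
At the later end it is $\Re(x-y)$. These cancel on every cut at a positive time.

We use Guionnet's formula \cite[Section 2]{Gui}. For ends of finite logarithmic energy,
\[
-\mathcal K_{\mathcal D}=\frac12\inf\int_0^h\!\!\int\Big(\frac{j^2}\rho+\frac{\pi^2}3\rho^3\Big)dx\,dt ,
\]
where the infimum is over solutions of $\partial_t\rho+\partial_xj=0$ with the given ends. It is stated there for mass one and $h=1$, and the general case follows by scaling.

So $-\mathcal K_{\mathcal D}$ is jointly convex in the two ends, also when the mass varies. In the last slab only the earlier end varies, and convexity passes to the limit when $\nu$ is approximated by measures of finite energy. Hence
\[
\mathcal J''\ge-\Sigma(\delta\rho_0)\ge0 .
\]
This holds first for perturbations $w_j$ that are polynomial multiples of $\sigma$, and then in general by density.

As $\mathcal J''$ is a compact perturbation of $\|w\|_*^2+|\mathbf n'|^2$, it remains to exclude null vectors. A null vector has $\delta\rho_0=0$, and hence $\mathbf n'=0$. By the Euler equation its coefficients $w_j(T_l)$ decay exponentially. It is therefore produced by analytic displacements of the slices at positive times.

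But $\det\mathsf p_h(X,X')$ is $\prod_i\mathsf p_h(x_i,x_i')$ times a non-intersection probability, which is log-concave by Pr\'ekopa's theorem \cite{Pre}. So, for fixed $\Lambda$, the integrand of \eqref{eq:chain} is strongly log-concave, with constant $cN$. The second derivative of $\mathcal J$ along a nonzero displacement is thus positive. By stationarity it equals $\mathcal J''$, so the null vector is zero.
\end{proof}

\subsection{A Laplace method for the GUE}

For $R>1$ close to one and $f=\sum_{l\ge1}f_lT_l(\cdot/2)$, put $\|f\|^2=\sum R^{2l}|f_l|^2$. Give $w$ the dual norm $\|w\|$. We take $R$ so close to one that the $\mathcal G_k$ are also analytic for a larger value of $R$. Their Taylor coefficients are then nuclear with respect to $\|\cdot\|$.

We use the following result of \cite{EM,BG1}. Restrict the GUE of size $n$ to spectra in a small neighbourhood of $[-2,2]$. Then, uniformly for real $f$ with $\|f\|\le\varepsilon n$,
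\begin{equation}\label{eq:onecut}
\log\mathbb E\,e^{w(f)}=\sum_{k\le K}n^{2-2k}\Phi_k(f/n)+O(n^{-2K}).
\end{equation}
The $\Phi_k$ are analytic and vanish at $0$, and $\Phi_0(f)=\frac18\sum lf_l^2+O(\|f\|^3)$. Let $\gamma$ be the limiting Gaussian law of $w$, which has Cameron--Martin norm $\|\cdot\|_*$.

\begin{lemma}\label{lem:laplace}
Let $\mathcal Q$ be a nuclear quadratic form with $\mathcal Q\le(\frac12-c)\|w\|_*^2$. Let $\mathcal E$ be the event that all spectra are close to $[-2,2]$ and $\|w\|\le\varepsilon N$, with $\varepsilon$ small.
\begin{enumerate}
\item[\rm(a)] $\mathbb E[e^{\mathcal Q(w)}\mathbf 1_{\mathcal E}]$ is bounded.
\item[\rm(b)] Let $P$ be a nuclear polynomial, and let $f_0$ be complex with $\|f_0\|^2=O(\log N)$. Then $\mathbb E[e^{\mathcal Q(w)+w(f_0)}P(w)\mathbf 1_{\mathcal E}]$ has a complete expansion in the $1/n_j$. Its leading term is the integral against $\gamma$. The other terms are integrals against polynomial multiples of $\gamma$.
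\end{enumerate}
\end{lemma}

\begin{proof}
Write $\mathcal Q=\mathcal Q_+-\mathcal Q_-$, using the spectral decomposition relative to $\|\cdot\|_*$. There are independent Gaussian functions $f_\pm$ of finite norm such that
\[
e^{\mathcal Q(w)}=\mathbb E_f\,e^{w(f_++if_-)} .
\]

(a) On $\mathcal E$, the weight $e^{w(f_+)}$ shifts the mean of $f_+$ by $O(\varepsilon N)$. So
\[
e^{\mathcal Q(w)}\le2\,\mathbb E_f\big[e^{w(f_+)};\ \|f_+\|\le C\varepsilon N\big].
\]
By \eqref{eq:onecut}, the GUE expectation of $e^{w(f)}$ in this range is at most $C\exp(\frac18\sum lf_l^2+C\varepsilon\|f\|^2)$. For small $\varepsilon$ this is integrable against the law of $f_+$, because of the hypothesis on $\mathcal Q$.

(b) The proof of (a) gives some room in the exponent. By H\"older's inequality we may therefore restrict to $\|f_\pm\|^2\le K_0\log N$, at the cost of an arbitrarily high power of $1/N$ when $K_0$ is large. In this range we may also drop the condition on $\|w\|$.

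For real $f$ in this range, \eqref{eq:onecut} expands $\mathbb E\,e^{w(f)}$ as $\exp(\frac18\sum lf_l^2)$ times a series with polynomial coefficients. The error is $O(N^{CK_0-K})$. For $f=f_1+if_2$, consider the error at $f_1+zf_2$ as a function of $z$. It is entire, and it is $O(N^{CK_0})$ for $|z|\le3$. The two-constants theorem bounds it by $O(N^{CK_0-cK})$ at $z=i$.

Take $K\gg K_0$. Produce $P$ by differentiating in $f$, and integrate over $f_\pm$.
\end{proof}

\subsection{Confinement of the paths}

\begin{lemma}\label{lem:confine}
Fix any neighbourhood of the base point. If $\Lambda$ satisfies the three conditions in {\rm(R3)} with $\delta$ small enough, then the conditional probability that $(X_1,\dots,X_{L-1})$ is admissible and lies in that neighbourhood is $1-O(e^{-cN})$.
\end{lemma}

\begin{proof}
The numbers $n_j$ assign a cut to every coordinate. They also assign a reference position, namely the corresponding quantile in that cut. Let $\mathsf g$ be the larger of two quantities: the maximal distance of a coordinate from its cut, and the root mean square distance from the reference positions. Then $\mathsf g$ is convex and $1$-Lipschitz. The conditional law is log-concave, so $\varphi(a)=\mathbb P(\mathsf g\le a\mid\Lambda)$ is log-concave in $a$.

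Fix a small $a$, and condition on $\mathsf g\le a$. Then \eqref{eq:gue} applies. By Lemma~\ref{lem:energy}, the exponent is at most
\[
\text{const}+\mathcal Q(w)+\delta'N^2,
\]
where $\mathcal Q$ is as in Lemma~\ref{lem:laplace} and $\delta'\to0$ with $\delta$. Restricting to small $\|w\|/N$ bounds the normalization below by $e^{\text{const}-\delta'N^2}$. By Lemma~\ref{lem:laplace}(a), $\|w\|/N$ is therefore as small as we wish, except with probability $e^{-cN^2}$.

When $\|w\|/N$ is small, the root mean square condition is slack. Moreover, by stationarity, the derivative of the exponent in any single coordinate is a small multiple of $N$. Moving one point back into its cut, as in the proof of \cite[Theorem 2.6.6]{AGZ}, shows that a point lies at distance $a/2$ from its cut with probability at most $e^{-cN}$. Thus $\varphi(a/2)\ge\frac12\varphi(a)$.

The matrix description of the bridges gives $\varphi(C)\ge\frac12$ for a large constant $C$. Log-concavity of $\varphi$ now gives $\varphi(a/2)\ge c$. Since the law is strongly log-concave with constant $cN$, Gaussian concentration yields $\varphi(a)\ge1-e^{-cN}$.
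\end{proof}

\subsection{Conclusion}

By (R3) and Lemma~\ref{lem:confine}, $Z_N$ equals \eqref{eq:gue} up to a relative error $O(N^{2-K})$. This remains true however small the admissible neighbourhood is taken.

It follows that $\mathcal G_0$ has zero derivative in $(w,\mathbf n')$ at the origin. Otherwise a small analytic displacement of $\mu$, or a small change of $\mathbf n/N$, would lower $\mathcal J$. A neighbourhood of the new point would then carry $e^{cN^2}$ times more mass than a sufficiently small neighbourhood of the base point.

By Taylor's formula, the exponent in \eqref{eq:gue} is
\[
N^2\mathsf F_0+N\mathsf F_1(\delta_N)+\tfrac12\|w\|_*^2-\tfrac12\mathcal J''(w,\mathbf n')+\mathcal L(w,\mathbf n',\delta_N)+\sum_{k\ge1}N^{-k}R_k(w,\mathbf n',\delta_N).
\]
Here $\mathcal L$ is a polynomial of degree at most two that is affine in $(w,\mathbf n')$, and the $R_k$ are polynomials. On the admissible set, the last sum is bounded by $C+\varepsilon(\|w\|^2+|\mathbf n'|^2)$, with $\varepsilon$ small. The same bound holds in the weaker norm that belongs to the larger value of $R$, and that norm is a nuclear form.

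By Lemmas~\ref{lem:energy} and \ref{lem:laplace}(a), the term of index $\mathbf n$ is at most $Ce^{-c|\mathbf n'|^2}$ times $e^{N^2\mathsf F_0+N\mathsf F_1}$. We may therefore assume that $|\mathbf n'|^2=O(\log N)$. The same lemmas bound all moments of $\|w\|$ under the weight. So we can expand the exponential of $\sum N^{-k}R_k$ to any order.

Apply Lemma~\ref{lem:laplace}(b) to each resulting term, and expand each $1/n_j$ in powers of $1/N$. The Gaussian integral over $w$ turns $\mathcal J''$ into
\[
\langle\mathbf n',\mathsf B\mathbf n'\rangle=\min_w\mathcal J''(w,\mathbf n'),
\]
which is positive definite by Lemma~\ref{lem:energy}. Completing the square in $\mathbf n'$ defines $\mathbf e$ and $\mathsf F_2$. This proves (a). The terms of \eqref{eq:gue} are the contributions of the individual values of $\mathbf n$, which proves (b).

On the admissible set, $\sum f(\lambda_i)-N\int f\,d\mu$ is a real linear form in $(w,\mathbf n',\delta_N)$. Its characteristic function is bounded off that set. Adding $iz$ times this form to $\mathcal L$, and keeping the leading order, proves (c). \qed

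\medskip
\noindent\emph{Proof of Theorem~\ref{thm:two}.}
In \eqref{eq:chain} we now integrate over $X_L=\Lambda'$ as well, with the weight $\Delta(\Lambda')e^{-N\sum(W(\lambda_i')-\lambda_i'^2/2)}$. The intervals of $\nu$ become cuts, and $\mathcal J$ gains the terms
\[
-\tfrac12\Sigma(\rho_1)+\int(W-x^2/2)\,d\rho_1 .
\]
In Lemma~\ref{lem:energy} we get $\mathcal J''\ge-\Sigma(\delta\rho_0)-\Sigma(\delta\rho_1)$, so a null vector leaves both ends fixed. Lemma~\ref{lem:confine} is applied conditionally on both ends. The net number of factors $\mathsf z$ is $1+\ell+\ell'-r=g+2$. Everything else is unchanged. \qed

\section{The even model and phase transitions}\label{sec:disc}

In \cite{BDK} the source has two eigenvalues of equal multiplicity, so its only gap level is $1/2$. By symmetry, $\mu$ has the same gap level exactly when $0\notin\supp\mu$.

Case~I of \cite{BDK}, in which the constraint is inactive, corresponds to two blocks. Cases~II and~III correspond to one block. The formula $g=\ell-r$ then gives $\ell-2$ and $\ell-1$, which are the genera found there. For the quartic potential, Cases~I and~II both have two intervals. In Case~I the number of positive eigenvalues is locked at $N/2$, whereas in Case~II it is a discrete Gaussian variable.

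Theorems~\ref{thm:main} and \ref{thm:two} concern the regular case only, and we have not proved that regularity is generic. They say nothing at the transitions where two liquid regions touch, where the density of $\mu$ degenerates, or where a stray eigenvalue appears. The exclusion of equal merging and splitting times in (R2) is a limitation of our slicing, and we do not expect a transition there. We also expect $i\mathsf B/2\pi$ to be a period matrix of the surface obtained by gluing the liquid regions to the eigenvalue plane. This is not proved here.

\begin{thebibliography}{99}
\bibitem{AGZ} G.W. Anderson, A. Guionnet and O. Zeitouni, An Introduction to Random Matrices, Cambridge University Press, 2010.
\bibitem{Bia} P. Biane, On the free convolution with a semi-circular distribution, Indiana Univ. Math. J. 46 (1997), 705--718.
\bibitem{BDK} P. Bleher, S. Delvaux and A.B.J. Kuijlaars, Random matrix model with external source and a constrained vector equilibrium problem, Comm. Pure Appl. Math. 64 (2011), 116--160.
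\bibitem{BDE} G. Bonnet, F. David and B. Eynard, Breakdown of universality in multi-cut matrix models, J. Phys. A 33 (2000), 6739--6768.
\bibitem{BGG} G. Borot, V. Gorin and A. Guionnet, Macroscopic asymptotics in discrete beta-ensembles and random tilings, arXiv:2601.16377.
\bibitem{BG1} G. Borot and A. Guionnet, Asymptotic expansion of $\beta$ matrix models in the one-cut regime, Comm. Math. Phys. 317 (2013), 447--483.
\bibitem{BG2} G. Borot and A. Guionnet, Asymptotic expansion of matrix models in the multi-cut regime, Forum Math. Sigma 12 (2024), e13.
\bibitem{BGK} G. Borot, A. Guionnet and K.K. Kozlowski, Large-$N$ asymptotic expansion for mean field models with Coulomb gas interaction, Int. Math. Res. Not. (2015), 10451--10524.
\bibitem{BH} E. Br\'ezin and S. Hikami, Level spacing of random matrices in an external source, Phys. Rev. E 58 (1998), 7176--7185.
\bibitem{dB} N.G. de Bruijn, The roots of trigonometric integrals, Duke Math. J. 17 (1950), 197--226.
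\bibitem{CW} T. Claeys and D. Wang, Random matrices with equispaced external source, Comm. Math. Phys. 328 (2014), 1023--1077.
\bibitem{DKM} M. Duits, A.B.J. Kuijlaars and M.Y. Mo, The Hermitian two matrix model with an even quartic potential, Mem. Amer. Math. Soc. 217 (2012), no. 1022.
\bibitem{EM} N.M. Ercolani and K.D.T-R McLaughlin, Asymptotics of the partition function for random matrices via Riemann--Hilbert techniques and applications to graphical enumeration, Int. Math. Res. Not. (2003), 755--820.
\bibitem{Ey} B. Eynard, Large $N$ expansion of convergent matrix integrals, holomorphic anomalies, and background independence, J. High Energy Phys. 03 (2009), 003.
\bibitem{Gui} A. Guionnet, First order asymptotics of matrix integrals; a rigorous approach towards the understanding of matrix models, Comm. Math. Phys. 244 (2004), 527--569.
\bibitem{GN} A. Guionnet and J. Novak, Asymptotics of unitary multimatrix models: the Schwinger--Dyson lattice and topological recursion, J. Funct. Anal. 268 (2015), 2851--2905.
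\bibitem{GZ} A. Guionnet and O. Zeitouni, Large deviations asymptotics for spherical integrals, J. Funct. Anal. 188 (2002), 461--515.
\bibitem{Hua} J. Huang, Edge universality for nonintersecting Brownian bridges, arXiv:2011.01752.
\bibitem{KM} S. Karlin and J. McGregor, Coincidence probabilities, Pacific J. Math. 9 (1959), 1141--1164.
\bibitem{MFS} A. Mart\'{\i}nez-Finkelshtein and G.L.F. Silva, Spectral curves, variational problems and the Hermitian matrix model with external source, Comm. Math. Phys. 383 (2021), 2163--2242.
\bibitem{Mat} A. Matytsin, On the large-$N$ limit of the Itzykson--Zuber integral, Nuclear Phys. B 411 (1994), 805--820.
\bibitem{Nov} J. Novak, On the complex asymptotics of the HCIZ and BGW integrals, arXiv:2006.04304.
\bibitem{Pre} A. Pr\'ekopa, On logarithmic concave measures and functions, Acta Sci. Math. (Szeged) 34 (1973), 335--343.
\bibitem{Sh1} M. Shcherbina, Fluctuations of linear eigenvalue statistics of $\beta$ matrix models in the multi-cut regime, J. Stat. Phys. 151 (2013), 1004--1034.
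\bibitem{Sh2} M. Shcherbina, Change of variables as a method to study general $\beta$-models: bulk universality, J. Math. Phys. 55 (2014), 043504.
\bibitem{ZJ} P. Zinn-Justin, Universality of correlation functions of Hermitian random matrices in an external field, Comm. Math. Phys. 194 (1998), 631--650.
\end{thebibliography}
\end{document}
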